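# Cancellation and unique factorization for tensor products of Euclidean lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an isometry $L\otimes M\simeq L\otimes N$ between positive definite lattices forces $M\simeq N$, which answers a question of Kitaoka. More precisely, any two tensor decompositions of an indecomposable lattice have a common refinement. The proof studies the finite groups generated by permutations of tensor factors in large tensor powers. It uses the classification of finite simple groups and a theorem of Bartels and Malinin.

## 1. Introduction

### 1.1. Kitaoka's problem

By a *lattice* we mean a nonzero free $\mathbb Z$-module of finite rank with a positive definite real inner product. By a theorem of Eichler and Kneser, a lattice is in a unique way an orthogonal sum of indecomposable sublattices. Kitaoka raised the corresponding questions for the tensor product, and in particular asked whether it obeys the cancellation law (see [Ki, Chap. 7] and the series of papers quoted there).

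His positive results rest on lattices of *E-type*, that is, lattices $L$ such that all minimal vectors of every $L\otimes M$ are pure tensors. He showed that lattices of rank $\le 43$ are of E-type. By an example of Steinberg, this fails in large rank [MH, Chap. II, §9]. To our knowledge, the general case has remained open.

**Theorem A.** *Let $L,M,N$ be lattices. If $L\otimes M\simeq L\otimes N$, or if $M^{\otimes k}\simeq N^{\otimes k}$ for some $k\ge1$, then $M\simeq N$.*

### 1.2. The refinement theorem

A *tensor factor* of a lattice $V$ is a subring $A=\mathrm{End}(L)\otimes1$ of $\mathrm{End}(V)$ arising from an isometry $V\simeq L\otimes M$. Its commutant $A'=1\otimes\mathrm{End}(M)$ is a tensor factor too.

**Theorem B.** *Let $A,B$ be tensor factors of an indecomposable lattice $V$. There is an isometry $V\simeq N_1\otimes N_2\otimes N_3\otimes N_4$ under which the rings $\mathrm{End}(N_i)$ are $A\cap B$, $A\cap B'$, $A'\cap B$ and $A'\cap B'$.*

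The example of $\mathbb Z^6=\mathbb Z^2\otimes\mathbb Z^3$ shows that indecomposability is needed. Call a lattice *prime* if it is indecomposable, has rank $\ge2$ and covolume $1$, and is not a tensor product of two lattices of rank $\geq 2$.

**Corollary C.** *Every indecomposable lattice $V$ is similar to a product $P_1\otimes\dots\otimes P_r$ of prime lattices, unique up to order and isometry. The group $\mathrm O(V)$ is generated by $-1$, the $\mathrm O(P_i)$, and the permutations of isometric factors.*

### 1.3. The general method

Minimal vectors play no role. A tensor factor $X$ of $V$ gives an action of $\mathrm S_k$ on $V^{\otimes k}$, which permutes the copies of $X$ and leaves those of $X'$ in place. The actions attached to $A,A',B,B'$ generate a finite group, and we let $k$ grow.

We first show that an isometry $x$ of $L\otimes M$ is a pure tensor when its copies in $L\otimes M^{\otimes k}$ generate solvable groups (§§3, 5). A variant shows that a nontrivial isometry of $V^{\otimes k}$ moves a fixed proportion of the space (§6). This leaves room only for simple groups of rank $O(k)$, whose natural modules are described by a pair of idempotents (§7). In such a module, noncommuting idempotents would produce an isometry violating the first statement.

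### 1.4. Results used

Besides standard finite group theory (Clifford theory, the generalized Fitting subgroup, and the theorems of Jordan and O'Nan–Scott, see [DM]), we use the classification of finite simple groups, the solvability of their outer automorphism groups, and the following results.

**(R1)** [BM, Main Theorem]. Let $K/\mathbb Q$ be finite Galois and $G\subset\mathrm{GL}_n(\mathcal O_K)$ a finite Galois-stable subgroup. Then $G$ is of *A-type*: there is a decomposition $\mathbb Z^n=\bigoplus L_i$ such that each $g\in G$ sends each $L_i$ onto a root of unity times some $L_j$. This is used only in Lemma 3.3.

**(R2)** Let $\chi\ne1$ be an irreducible character of a quasisimple group of Lie type over $\mathbb F_q$, and let $g$ be noncentral. Then $|\chi(g)|/\chi(1)=O(q^{-1/2})$ [Gl]. If the group is classical and all eigenspaces of $g$ in the natural module have codimension $\ge s$, this ratio is at most $q^{-\sqrt s/481}$ [LST, Thm. 1.2.1]. For $g\in\mathrm S_m$ with boundedly many fixed points, $|\chi(g)|\le\chi(1)^{1/2+o(1)}$ [LS].

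**(R3)** [LP, Thm. 0.2]. A finite subgroup of $\mathrm{GL}_d$ over any field has a normal series with successive quotients a unipotent group, an abelian group, a product of simple groups, and a group of order bounded in terms of $d$.

**(R4)** [GPRV]. A permutation group of degree $s$ has composition length $O(s)$. A completely reducible subgroup of $\mathrm{GL}_d(\mathbb F_p)$ has composition length $O(\log p^d)$.

The slice algebras below are the "support algebras" of quantum information theory [SW]. The reduction to primitive groups in Lemma 4.2 is in the spirit of [FT].

## 2. General conventions and notations

(i) Every orthogonal summand of a lattice is a sum of its indecomposable components. Hence *the orthogonal projections lying in $\mathrm{End}(L)$ commute*. We write $*$ for the adjoint. A subring of $\mathrm{End}(L)$ is *self-adjoint* if its real span is $*$-stable.

(ii) An element of $\mathrm O(L\otimes M)$ is *split* if it equals $u\otimes w$ with $u\in\mathrm O(L)$ and $w\in\mathrm O(M)$, or equivalently if it normalizes $1\otimes\mathrm{End}(M)$. With more factors we say *completely split*.

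(iii) The *$L$-slices* of $x\in\mathrm{End}(L\otimes M)$ are the $(\mathrm{id}\otimes\theta)(x)$, for $\theta:\mathrm{End}(M)\to\mathbb Z$ linear. Let $x_j$ be the copy of $x$ acting on $L$ and the $j$-th factor $M$ of $L\otimes M^{\otimes k}$. Then $x_1$ and $x_2$ commute if, and only if, the $L$-slices of $x$ commute.

(iv) We call $L$ the *hub* and the copies of $M$ the *sites*. A *star group* is a subgroup $Q$ of $\bigcup_k\mathrm O(L\otimes M^{\otimes k})$ normalized by the permutations of the sites. We set $Q_I=Q\cap\mathrm O(L\otimes M^{\otimes I})$ and $Q_k=Q_{[k]}$, with $[k]=\{1,\dots,k\}$. The *star* of $x\in\mathrm O(L\otimes M)$ is the group generated by the $x_j$.

(v) We write $\tau$ for the trace divided by the dimension. A finite group is *$b$-bounded* if its nonabelian composition factors have order $\le b$. This passes to subgroups and products. For $G$ locally finite, $G^\infty$ is the union of its finite perfect subgroups.

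(vi) Let $D_b(G)$ be the intersection of $[G,G]$ with the kernels of all morphisms $G\to\mathrm S_b$. It is functorial, and by compactness it commutes with increasing unions of finite groups. A family of groups is *tame* if some iterate $D_b^N$ kills all its members. Tameness passes to subgroups, to products, and to extensions of bounded length. A tame locally solvable group is solvable. For fixed $d$ and $b$, the finite subgroups of $\mathrm{GL}_d(\mathbb C)$ are tame by Jordan's theorem, and the $b$-bounded subgroups of $\mathrm{GL}_d$ over all fields are tame by (R3).

(vii) Call a finite group *monolithic* if it has a unique minimal normal subgroup and this subgroup is nonabelian. Let $\varphi$ map a finite group $G$ onto a monolithic group, and let $H$ be minimal among the normal subgroups with $\varphi(H)\neq1$. Then $H$ is perfect, and *every normal subgroup $K$ not containing $H$ lies in $\ker\varphi$*. Indeed $[H,K]\subset H\cap K\subset\ker\varphi$, and $\varphi(H)$ has trivial centralizer.

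## 3. Split isometries

In this section $L$ and $M$ are indecomposable.

**Lemma 3.1.** *Let $C\subset\mathrm{End}(L)$ be a commutative self-adjoint ring. Any two characters $C\to\overline{\mathbb Z}$ are linked by a chain of congruences modulo maximal ideals of $\overline{\mathbb Z}$.*

*Proof.* The ring $C$ consists of normal operators, so it is reduced. Each linkage class is stable under the inertia groups, hence under the Galois group by Minkowski's theorem. The classes therefore partition $\mathrm{Spec}\,C$ into disjoint closed subsets. The corresponding idempotents of $C$ are orthogonal projections, so there is only one class. $\square$

**Lemma 3.2.** *The lattice $L\otimes M$ is indecomposable.*

*Proof.* Let $e\in\mathrm{End}(L\otimes M)$ be an orthogonal projection. Its copies $e_1,e_2$ commute by §2(i), so its $L$-slices commute. So do its $M$-slices. Thus $e\in C\otimes C'$ for saturated commutative self-adjoint rings $C,C'$. For characters $\chi,\psi$ of these rings, $(\chi\otimes\psi)(e)$ is $0$ or $1$, and it is constant by Lemma 3.1. $\square$

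**Lemma 3.3.** *Let $x\in\mathrm O(L\otimes M)$ satisfy $x(1\otimes\mathrm{End}\,M)x^{-1}\subset C\otimes\mathrm{End}\,M$, with $C$ commutative and self-adjoint. Then $x$ is split.*

*Proof.* The lattice $E=\mathrm{End}(M)$, with the form $\mathrm{tr}(a^*b)$, is indecomposable by Lemma 3.2. For a character $\chi$ of $C$, put $\beta_\chi(b)=(\chi\otimes\mathrm{id})(x(1\otimes b)x^{-1})$. This is a $*$-automorphism of $E_{\mathbb C}$, hence is unitary, and it is defined over the integers of a number field. The set of $\beta_\chi$ is Galois-stable. All conjugates of their products are therefore unitary, so they generate a finite Galois-stable group $G$.

Let $g\in G$ and let $g^\gamma$ be a Galois conjugate. By (R1), $g^{-1}g^\gamma$ acts by scalars on the summands of a direct decomposition of $E$. Its eigenspaces are orthogonal, so it is a scalar. It fixes $1\in E$, so $g^\gamma=g$. Thus $G\subset\mathrm O(E)$.

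If $\chi$ and $\chi'$ are congruent, then $g=\beta_\chi^{-1}\beta_{\chi'}$ is $1$ modulo a prime. By Minkowski's lemma, $g^2=1$ and $(1+g)/2$ is integral. Hence $g=\pm1$, and so $g=1$. By Lemma 3.1 all the $\beta_\chi$ are equal, which means that $x$ normalizes $1\otimes E$. $\square$

**Lemma 3.4.** *If $x\in\mathrm O(L\otimes M)$ satisfies $x_2^{-1}x_1x_2=x_1(u\otimes w\otimes w')$ with isometries $u,w,w'$, then $x$ is split.*

*Proof.* Let $S$ be the real span of the $L$-slices of $x$. Slicing along the first site gives $x^{-1}(S\otimes1)x\subset Su\otimes w'$. Let $\mathfrak A$ be the algebra generated by $SS^*$. It is $*$-stable, and it is defined over $\mathbb Q$ since $S^*$ is spanned by the slices of $x^{-1}$. The inclusion above shows that $x$ normalizes $\mathfrak A\otimes1$.

Now $x(1\otimes\mathrm{End}\,M)x^*$ lies in $\mathfrak A\otimes\mathrm{End}\,M$ and commutes with $x(\mathfrak A\otimes1)x^{-1}=\mathfrak A\otimes1$. We apply Lemma 3.3 to the integral points of the center of $\mathfrak A$. $\square$

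**Corollary 3.5.** *The elements of a solvable star group are completely split.*

*Proof.* By induction on the derived length, we may assume this for commutators. Let $x\in Q_I$. Its commutator with a copy on disjoint sites shows $x=u\otimes w$ with $w\in\mathrm O(M^{\otimes I})$, by Lemma 3.4. For $i\in I$, its commutator with a copy sharing only the site $i$ shows that $w$ splits off that site. $\square$

## 4. Four lemmas on finite groups

### 4.1. Primitive groups

Let $X$ be either a primitive permutation group acting on its permutation module $W$ over $\mathbb C$, or a finite primitive subgroup of $\mathrm{GL}(W)$. Let $R\lhd X$. Denote by $\mathcal A$ the Fitting subgroup $F(R)$ modulo its scalar elements, and by $\mathcal T$ the set of components of $R$.

**Lemma 4.1.**

1. *The group $\mathcal A$ is abelian of squarefree exponent, and the nonscalar elements of $F(R)$ have trace $0$. We have $|\mathcal A|\le(\dim W)^2$ and $2^{|\mathcal T|}\le\dim W$.*
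2. *The elements of $R$ centralizing $\mathcal A$ and all components form a metabelian group.*
3. *If $g\in X$ and $|\tau(g)|\ge c>0$, then $|[\mathcal A,g]|$ and the number of components moved by $g$ are bounded in terms of $c$.*

*Proof.* In the permutation case, $F(R)$ is trivial or is regular and elementary abelian. In the linear case its characteristic abelian subgroups are scalar. This forces nilpotency class $\le2$ and squarefree exponent for $\mathcal A$, and each nonscalar element is conjugate to a different scalar multiple of itself. This gives the assertions on $\mathcal A$. Part (2) holds because the generalized Fitting subgroup contains its centralizer.

In the permutation case, by O'Nan–Scott, a point stabilizer in the product of the components is a direct product of proper subgroups of single components and of full diagonals of larger blocks of components. Call $S\subset\mathcal T$ *free* if it contains no such block. In the linear case call every $S$ free. For $S$ free, the restriction of $W$ to $E_S=\prod_{T\in S}T$ is a multiple of $\bigotimes_{T\in S}W_T$, where $W_T$ is nontrivial irreducible or is a transitive permutation module of degree $\ge5$. This gives the bound on $|\mathcal T|$.

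For any subgroup $H$, Cauchy–Schwarz applied to the average of the $hgh^{-1}$ gives
$$|\tau(g)|^2\le\frac1{|H|}\sum_{h\in H}\tau(g^{-1}hgh^{-1}).$$
For $H=F(R)$ the right side is at most $1/|[\mathcal A,g]|$. If $g$ moves $m$ components, choose $S$ free with $S\cap gS=\emptyset$ and $|S|\ge m/6$, and take $H=E_S$. By orthogonality of characters, the right side is at most the dimension-weighted mean of $\chi(1)^{-2}$ over the constituents $\chi$ of $W|_{E_S}$. This mean is at most $2^{-|S|}$. $\square$

### 4.2. Fixed spaces

**Lemma 4.2.** *For each prime $p$ and $c>0$ there is $b$ with the following property. If $G\subset\mathrm{GL}_N(\mathbb C)$ is finite irreducible, and each subgroup of order prime to $p$ fixes a subspace of dimension $\ge cN$, then $G$ is $b$-bounded.*

*Proof.* Put $\varepsilon=c/4$, and choose $\ell_0$ larger than $p$, $1/\varepsilon$ and the bounds of Lemma 4.1(3) for $\varepsilon$. Every large enough nonabelian simple group $T$ has an element $g_T$ of prime order $\ell\ge\ell_0$ whose nontrivial powers satisfy $|\tau|\le\varepsilon$ in all nontrivial irreducible projective representations. This follows from (R2):

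- In Lie type with $q$ large, take any element of large prime order.
- For classical groups of large rank with $q$ bounded, take a permutation matrix with many $\ell$-cycles.
- In $\mathrm{Alt}_m$, take a product of $\lfloor m/\ell\rfloor$ disjoint $\ell$-cycles. For spin representations, restrict to the central product of the double covers of the corresponding groups $\mathrm{Alt}_\ell$. Each acts faithfully in every constituent, so $|\tau|$ decays exponentially with $m$.

Suppose $G$ has a chief factor $T^u$ with such a $T$. Apply §2(vii) to the action on this factor. We get a perfect normal subgroup $H$ whose only simple quotients are the $u$ copies of $T$. Let $g\in H$ be an $\ell$-element lifting $(g_T,\dots,g_T)$, and let $g'$ generate $\langle g\rangle$. Then $H$ is the normal closure of $g'$ in $H$.

We claim $|\tau(g')|\le2\varepsilon$ in each nontrivial irreducible representation of $H$. Passing to blocks of imprimitivity, it suffices to treat a primitive image $X$ as in §4.1. Take $R=X$. If $|\tau(g')|>\varepsilon$, the $\ell$-element $g'$ acts trivially on $\mathcal A$ and $\mathcal T$, hence so does $X$. As $X$ is perfect, Lemma 4.1(2) shows that $X$ is the product of its components. The choice of $g_T$ then gives $|\tau(g')|\le\varepsilon+1/\ell$, where $1/\ell$ accounts for the trivial constituent of a permutation module.

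The group $H$ has no nonzero fixed vector in $\mathbb C^N$. Thus $\langle g\rangle$ fixes a proportion at most $2\varepsilon+1/\ell<c$ of the space, a contradiction. $\square$

**Lemma 4.3.** *Let $G\subset\mathrm{GL}_N(\mathbb C)$ be finite with $\mathrm{rk}(g-1)\ge cN$ for all $g\ne1$. If a product of $r$ nonabelian simple groups is a subquotient of $G$, then $r=O(c^{-1}\log N)$.*

*Proof.* We may assume the product is a quotient. Each factor gives a normal subgroup as in §2(vii), and this subgroup acts nontrivially on irreducible constituents of total dimension $\ge cN$. So at least $cr$ of the quotients factor through a single constituent. It remains to show that an irreducible group $X$ of degree $d$ has $O(\log d)$ nonabelian simple quotients.

For primitive linear or permutation groups, Lemma 4.1 and (R4) bound even the number of nonabelian composition factors by $O(\log d)$. Otherwise, let $X$ permute $m>1$ blocks primitively, with kernel $K$. Only $O(\log m)$ of the quotients factor through $X/K$. Each of the others restricts to a simple quotient of $K$ with $X$-invariant kernel. It factors through some irreducible constituent of $K$, hence through all of them. These constituents have degree $\le d/m$, and we conclude by induction. $\square$

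### 4.3. Alternating groups acting with bounded rank

**Lemma 4.4.** *Fix $b$ and $C$. Let $X=RY$ be finite, with $R$ normal and $b$-bounded, and $Y$ a product of alternating groups of large enough degrees. Let $U$ be an irreducible $X$-module over $\mathbb C$ or a finite field. Assume that $Y$ acts nontrivially and that $\mathrm{rk}(y-1)\le C$ for the $3$-cycles $y\in Y$. Then the images of all such $R$ form a tame family.*

*Proof.* We may assume the field algebraically closed. Write $U$ as a sum of blocks permuted by $X$, each primitive under its stabilizer. If $R$ is intransitive on the blocks, each $R$-orbit is moved by a $3$-cycle. It then spans a space of dimension $\le C$, and we are done by §2(vi).

Assume $R$ is transitive. Then $Y$ fixes every block. Otherwise, descend a maximal chain of invariant partitions of the set of blocks to the first level where $Y$ acts nontrivially. We find a primitive group of large degree with a nontrivial element moving at most $2C$ points. By Jordan's theorem it contains the alternating group. So does its transitive normal subgroup coming from $R$, which is absurd.

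Some alternating factor $Y_1$ acts nontrivially on a block. The stabilizers of the blocks in $RY_1$ are conjugate, so all have an image that is not $b$-bounded. Hence $Y_1$ acts nontrivially on every block, and there are at most $C$ blocks.

Let $R_1$ be the group induced on a block $U_1$ by its stabilizer in $R$. The dimension of $U_1$ is large. As in Lemma 4.1, each $f\ne1$ in $F(R_1)$ has $\mathrm{rk}(f-1)\ge\frac12\dim U_1$. A commutator $[f,y]$ differs from $1$ in rank $\le2C$, so $Y$ centralizes $F(R_1)$.

If $y$ moved a component of $R_1$, there would be many components. Some $[f,y]$ would then be nonscalar and act on only two of many tensor factors, again contradicting the rank bound. So $Y$ normalizes the components, and it centralizes them as they have bounded order.

Thus $U_1=U'\otimes U''$, where $U'$ is irreducible under the generalized Fitting subgroup of $R_1$ and $Y$ acts on $U''$ alone. This gives $\dim U'\le C$. The projective action of $R_1$ on $U'$ has abelian kernel, so §2(vi) concludes the proof. $\square$

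## 5. Star groups with small composition factors

### 5.1. Tameness

**Proposition 5.1.** *A star group $Q$ such that every $Q_k$ is $b$-bounded is tame.*

*Proof.* Fix $I$, set $P=Q_I$, and let $k\to\infty$. All bounds below, including those implicit in the word "tame", are independent of $I$ and $k$. Put $G=Q_k\mathrm S_k$ and $W=(L\otimes M^{\otimes k})_{\mathbb C}$. A module for a subgroup of $G$ is *small* if it is a subquotient of $W$ or of $(W\otimes W^*)^{\otimes4}$. Both spaces have the form $L'\otimes M'^{\otimes k}$ with $L',M'$ of bounded dimension.

*(a) Traces of $3$-cycles.* The constituents of a small $\mathrm{Alt}(J)$-module come from partitions of $j=|J|$ with boundedly many rows. The normalized character of a $3$-cycle is
$$\frac{3\sum\mathrm{content}^2-\frac32j(j-1)}{j(j-1)(j-2)},$$
where the sum runs over the boxes. So there are $c>0$ and $C$ such that $\tau(y)\ge c$ on every nonzero small $\mathrm{Alt}(J)$-module with $|J|>C$.

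Let $\omega$ be a point of a $G$-set with small permutation module, and let $\Sigma\subset[k]$. The $3$-cycles of $\Sigma$ fixing $\omega$ generate the product of the alternating groups of the parts of a partition of $\Sigma$. Call these parts the *$\Sigma$-classes* of $\omega$. There are at most $C$ of them. Otherwise, take for $J$ a set of representatives and apply the trace bound to the $\mathrm{Alt}(J)$-orbit of $\omega$: some $3$-cycle of $J$ fixes $\omega$, which is absurd.

*(b) A polynomial identity.* Call $Y\subset\mathrm S_k$ *ample* if it is the product of the alternating groups of at most $C$ disjoint sets of size $\ge\sqrt k$ that cover $I$. Let $P'\subset P$ be a subgroup. *If an ample $Y$ acts trivially on a small $\langle P',Y\rangle$-module, then the image of $P'$ is tame.*

Indeed, for $r>(\dim L')^2$ and elements $g_1,\dots,g_r\in Q_k$ on disjoint sets of sites, we have
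$$\sum_{\pi\in\mathrm S_r}\mathrm{sgn}(\pi)\,g_{\pi(1)}\cdots g_{\pi(r)}=0,$$
since the same alternating identity holds in $\mathrm{End}(L')$. Any $r$ elements of $P'$ have $Y$-conjugates on disjoint sites, so the image of $P'$ satisfies this identity. Its irreducible constituents then have degree $\le r/2$, and Jordan's theorem applies.

*(c) Primitive actions.* Let $X\subset G$ contain an ample $Y$. Suppose $X$ acts primitively, in either sense of §4.1, on a subquotient $W'$ of $W$ or $W\otimes W^*$. *Then the image of $P'=P\cap X$ is tame.*

Apply Lemma 4.1 to the image $R$ of $Q_k\cap X$. The kernel of its action on $\mathcal A$ and $\mathcal T$ is tame. In $\mathrm{End}(W')^{\otimes2}$, the elements $f\otimes f^{-1}$ with $f\in F(R)$ span the permutation module of $\mathcal A$, which is therefore small. The elements $z_T=\sum_{t\in T}t\otimes t^{-1}$, for $T\in\mathcal T$, are distinct, because $z_T$ determines the linear span of $T$. They span a small module $\mathcal A'$.

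It suffices to treat the action of $P'$ on $\mathcal A'$ and on the Sylow subgroups of $\mathcal A$. By (a) and Lemma 4.1(3), $y-1$ has bounded rank on these modules for each $3$-cycle $y\in Y$. Take a composition series of one of them under $\langle P',Y\rangle$. The group $Y$ acts nontrivially on boundedly many factors, and Lemma 4.4 applies to these. On each intermediate section, the normal closure of $Y$ is perfect and unipotent, hence trivial. So (b) applies to the section, or to its permutation module if it is finite. Finally, a group acting trivially on the graded pieces of a filtration of bounded length is tame.

*(d) Conclusion.* Write $W=\bigoplus_{\omega\in\Omega}W_\omega$, with summands permuted by $G$ and each $W_\omega$ primitive under $G_\omega$. The projections onto the $W_\omega$ embed $\mathbb C[\Omega]$ in $W\otimes W^*$.

Call $\omega$ *good* if, for every point of $P\omega$, each $i\in I$ lies in a $[k]$-class of size $\ge\sqrt k$. By (a) and $\mathrm S_k$-symmetry, the other points account for a proportion at most $C|P||I|/\sqrt k$ of $\dim W$.

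Let $\omega$ be good. Choose a maximal chain of subgroups $G=X_0\supset\dots\supset X_s=G_\omega$. Let $\omega_a$ be the image of $\omega$ in $G/X_a$, and set $P_a=P\cap X_a$. The $[k]$-classes of $\omega_a$ meeting $I$ define an ample $Y_a\subset X_a$. Put $\Sigma=[k]\smallsetminus I$. The partitions into $\Sigma$-classes of $\omega_0,\dots,\omega_s$ refine one another, so they change at most $C$ times. At a step $a\to a+1$ where they change, (c) shows that $P_a$ acts tamely on $X_a/X_{a+1}$.

Suppose they are constant from $a$ to $a'$, and let $\omega'\in P_a\omega_{a'}$. As $P$ commutes with the permutations of $\Sigma$, the point $\omega'$ has the same $\Sigma$-classes as $\omega_a$. Its $[k]$-classes refine those of $\omega_a$. A $[k]$-class of size $\geq\sqrt k$ meets $\Sigma$ in exactly one $\Sigma$-class. By goodness, $\omega'$ and $\omega_a$ therefore have the same $[k]$-classes meeting $I$. So $Y_a$ fixes $P_a\omega_{a'}$ pointwise, and $P_a$ acts tamely on this orbit by (b).

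Lastly, $P_s$ acts tamely on $W_\omega$ by (c). Hence, for fixed $b'$ and $N$, each $g\in D_{b'}^N(P)$ is trivial on all good $W_\omega$. Since $\tau(g)$ does not depend on $k$, it equals $1$, and $g=1$. $\square$

Together with Corollary 3.5, this gives the following.

**Corollary 5.2.** *If $L$ and $M$ are indecomposable and $x\in\mathrm O(L\otimes M)$ has a locally solvable star, then $x$ is split.*

### 5.2. Star groups fixing a vector of the hub

**Proposition 5.3.** *Let $L,M$ be indecomposable, and let $Q$ be a tame star group acting trivially on every $v\otimes M^{\otimes k}$, for some nonzero $v\in L$. Then $Q\subset\mathrm O(L)$.*

*Proof.* A split element of $Q$ lies in $\mathrm O(L)$. We shall use the following remark twice. Suppose $x\in Q\smallsetminus\mathrm O(L)$ normalizes a subgroup $H$ of $\mathrm O(L)$, and let $\tilde x$ be a copy of $x$ on disjoint sites. Then $x\tilde x^{-1}\notin\mathrm O(L)$, and the star group it generates centralizes $H$.

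In particular, *if $Q^\infty\subset\mathrm O(L)$ then $Q\subset\mathrm O(L)$*. Otherwise the remark gives a non-split element whose star centralizes $Q^\infty$. This star is locally solvable, contrary to Corollary 5.2.

Fix $b$ and argue by induction on the $N$ with $D_b^N(Q)=1$, for all $L$ and $M$ at once. Take a counterexample with $|Q\cap\mathrm O(L)|$ minimal. We may assume $Q=Q^\infty$. Then $Q$ has a nontrivial perfect image in $\mathrm S_b$. Choose a surjection $\varphi$ of $Q$ onto a monolithic group of largest possible order $\le b!$. Choose $I$ with $\varphi(Q_I)=\varphi(Q)$, let $k$ be large, and let $H\lhd Q_k$ be given by §2(vii).

Let $h\in H$. Regard $L\otimes M^{\otimes I}$ as the hub and the remaining factors as one site. Let $Q'$ be the star of $h$. It is generated by conjugates $h_j=\pi_jh\pi_j^{-1}$, where the permutations $\pi_j$ fix $I$ pointwise.

Let $\psi$ map $Q$ onto a monolithic group of order $\le b!$, and set $\psi_j(g)=\psi(\pi_jg\pi_j^{-1})$ for $g\in Q_k$. If $\psi_j(H)\ne1$, then $\ker\psi_j\subset\ker\varphi$, so by maximality $\psi_j=\theta\varphi$ for an isomorphism $\theta$. Restriction to $Q_I$ shows that $\theta$ is independent of $j$. Thus each $\psi(h_j)$ is $1$ or $\theta\varphi(h)$, and $\psi(Q')$ is cyclic.

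A finite group modulo its solvable radical embeds in the product of its monolithic quotients. Hence $Q'$ has solvable image under every morphism $Q\to\mathrm S_b$, and $Q'^\infty\subset D_b(Q)$. By induction and the second paragraph, $h\in\mathrm O(L\otimes M^{\otimes I})$.

So $H\subset Q_I$. Let $\tilde H\subset Q_k$ be a copy of $H$ on disjoint sites. Both are normal in $Q_k$, so $[H,\tilde H]\subset H\cap\tilde H\subset\mathrm O(L)$. Lemma 3.4 gives $H\subset\mathrm O(L)$. The initial remark now yields a counterexample inside $Q$ that centralizes the nonabelian group $H$. This contradicts minimality. $\square$

## 6. Isometries with many fixed vectors

**Proposition 6.1.** *Let $L,M$ be indecomposable. If $x\in\mathrm O(L\otimes M)$ is trivial on $v\otimes M$ for some nonzero $v\in L$, then $x\in\mathrm O(L)$.*

*Proof.* We must show that $z=x_1x_2^{-1}$ is trivial. Put $N=M^{\otimes2}$, and let $\Lambda$ be the ring generated by the $L$-slices of $z\in\mathrm O(L\otimes N)$. It is self-adjoint, as $z^*$ is a power of $z$. It acts on $v$ by a character $\epsilon:\Lambda\to\mathbb Z$, with $(\epsilon\otimes\mathrm{id})(z)=1$.

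Assume $z\neq1$. Then $\Lambda\ne\mathbb Z$, and the central idempotent of $\epsilon$ is not in $\Lambda$, since $L$ is indecomposable. So there are a prime $p$ and another simple factor $\mathfrak A$ of $\Lambda_{\mathbb Q}$ such that $\epsilon\bmod p$ factors through the image $\Lambda'$ of $\Lambda$ in $\mathfrak A$. We give $\Lambda_{\mathbb R}$ the inner product $\mathrm{tr}(a^*b)$ and let $\Lambda$ act by left multiplication. Let $Q$ be the star of $z$ acting with hub $\Lambda'$.

*The $Q_k$ are $b$-bounded for some $b$.* The lattice $\Lambda'\otimes N^{\otimes k}$ has the quotient $\mathbb F_p\otimes N^{\otimes k}$, on which $Q_k$ acts trivially. Put $c=1/(2\dim\mathfrak A)$. Let $W_k$ be the sum of the complex constituents $\chi$ of this lattice that contain the trivial $p$-Brauer character at least $c\chi(1)$ times. It is stable under $\mathrm S_k$ and occupies a proportion $\ge c$ of the space. The image of $Q_k$ on $W_k$ is $b$-bounded by Lemma 4.2. It remains to see that no $g\ne1$ in $Q$ acts trivially on infinitely many $W_k$.

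Suppose $g$ does. Let $K$ be generated by its conjugates under $Q$ and the site permutations. Let $U$ be the set of $u\in\mathfrak A$ such that $K$ fixes all tensors $u\otimes m$. Given $h\in K$, take a copy $\tilde z$ of $z$ on a site not used by $h$. As $\tilde z^{-1}h\tilde z\in K$, the element $h$ fixes all $\tilde z(u\otimes m)$. Slicing along that site shows that $U$ is a left ideal. Since $\mathfrak A$ is simple and $K\ne1$, we get $U=0$.

Hence some finite sum $q=\sum(h-1)^*(h-1)$, with $h\in K$, has a positive definite normalized partial trace $\bar q$ on the hub. Let $q^{(r)}$ be the mean of $r$ copies of $q$ on disjoint sites. The corresponding copies of $q-\bar q$ are orthogonal, so $\tau((q^{(r)}-\bar q)^2)=O(1/r)$. Thus $\ker q^{(r)}$ occupies a proportion $O(1/r)$ of the space. But it contains $W_k$ for infinitely many $k$. This is absurd for large $r$, and the claim follows.

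Now let $L'$ be the image of $\Lambda$ in $\mathbb Q\times\mathfrak A$, and let $L'_i$ be its indecomposable components. By Lemma 3.2, $z$ permutes the $L'_i\otimes N$. With $z_{ij}=x_ix_j^{-1}$ we have $z_{12}z_{23}=z_{13}$. So this permutation is idempotent, hence trivial, and the $L'_i$ are $\Lambda$-modules.

The line $\mathbb Q\times0$ lies in the span of one component $L''$. It is not the whole span, as $(1,0)\notin L'$. So $L''_{\mathbb Q}$ also contains a nonzero $\mathfrak A$-module. By Propositions 5.1 and 5.3, $z$ acts on $L''\otimes N$ as $u\otimes1$. The same identity gives $u^2=u$, so $u=1$. Then $\Lambda$ acts on $L''$ through $\epsilon$, a contradiction. $\square$

**Corollary 6.2.** *If $V$ is indecomposable of rank $n$, every $g\ne1$ in $\mathrm O(V^{\otimes k})$ satisfies $\mathrm{rk}(g-1)\ge n^{k-2}$.*

*Proof.* Single out one factor $V$. The condition that $g$ be trivial on $v\otimes V$ imposes at most $n\,\mathrm{rk}(g-1)$ linear conditions on $v\in V^{\otimes(k-1)}$. If the inequality failed, Proposition 6.1 would show that $g$ acts trivially on each factor. So $g$ would be a scalar with a nonzero fixed vector, that is, $g=1$. $\square$

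## 7. Finitary modules

Fix $V,A,B$ as in Theorem B. For $X\in\{A,A',B,B'\}$, let $s_X(i,j)$ be the isometry of a tensor power of $V$ exchanging the $X$-factors of the sites $i$ and $j$. For each $X$ these define an action of the symmetric group. The full exchange is $\sigma_{ij}=s_A(i,j)s_{A'}(i,j)=s_B(i,j)s_{B'}(i,j)$. Let $\Gamma_I$ be generated by all $s_X(i,j)$ with $i,j\in I$, and let $\Gamma=\bigcup_k\Gamma_{[k]}$.

A $\Gamma$-module over an algebraically closed field is *finitary* if the $s_X(i,j)-1$ have finite rank and
$$(g-1)(h-1)=0\quad\text{for }g\in\Gamma_I,\ h\in\Gamma_J,\ I\cap J=\emptyset.\tag{7.1}$$

### 7.1. Reduction to finitary modules

**Proposition 7.1.** *Let $x\in\Gamma_{I\sqcup J}$, and let $Q$ be its star for the hub $V^{\otimes I}$ and the site $V^{\otimes J}$. Assume that $Q$ has solvable image in every finitary module, and trivial image in characteristic $0$. Then $x$ is split.*

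*Proof.* By Corollary 5.2, it suffices to show that $Q_0=\langle x_1,\dots,x_r\rangle$ is solvable. Let $k=2m$ be large. Let $G\subset\mathrm O(V^{\otimes k})$ be the perfect group generated by the four actions of $\mathrm{Alt}_k$. The map $g\mapsto g\otimes g$ sends $\Gamma_{[m]}$ to $G$, with kernel in $\{\pm1\}$.

Let $\mathcal T$ be the set of simple factors of the socle of $G$ modulo its solvable radical. For $T\in\mathcal T$, let $d(T)$ be the least degree of a nontrivial projective representation in any characteristic. By the classification, $T$ has as a subquotient a product of at least $c\,d(T)$ nonabelian simple groups, with $c>0$ absolute. Lemma 4.3 and Corollary 6.2 give
$$\sum_{T\in\mathcal T}d(T)=O(k).\tag{7.2}$$

Consider a projective representation of $\mathrm{Alt}_k$ of degree $O(k)$. It lifts uniquely to a linear one, since faithful representations of the double cover have exponentially large degree. In it, $y-1$ has bounded rank for a $3$-cycle $y$. To see this, take $\ell\in\{3,5\}$ different from the characteristic, and diagonalize $\lfloor k/\ell\rfloor$ disjoint $\ell$-cycles. A character nontrivial on two of them has at least $c'k^2$ conjugates, so it cannot occur. The $\ell$-cycles thus move independent subspaces, each of bounded dimension. Finally, a $3$-cycle is a product of two $5$-cycles.

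Apply this to $E=\mathbb C[\mathcal T]$. Apply it also to a projective representation $E$ of degree $d(T)$ of any $T$ fixed by $G$. Here $G$ maps onto $T$, because $G$ is perfect, and so $d(T)$ is large.

Fix $j$. For large $k$, the lifts define a linear action of $\Gamma_{[j]}$ on $E$: each of its finitely many defining relations gives a scalar that differs from $1$ in bounded rank. For $g\in\Gamma_{[j]}$, the space $(g-1)E$ has bounded dimension. It is stable under the four alternating groups of the sites not used by $g$, so they act trivially on it. This is (7.1).

Consequently, any ultraproduct of such spaces $E$, with $k\to\infty$, is a finitary module. For $k$ large, it follows that $Q_0$ fixes every $T\in\mathcal T$, and that it induces a solvable group on each $T$ fixed by $G$.

Let $T$ be moved by $G$. Its orbit has at least $k$ elements, so $d(T)$ is bounded by (7.2). In the group $\mathrm{Alt}_k$ permuting whole sites, its stabilizer has index $O(k)$. So this stabilizer contains $\mathrm{Alt}([k]\smallsetminus\{i\})$ for some $i$, and that group centralizes $T$.

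The copies $x_a$ whose sites outside the hub avoid $i$ are conjugate under this group, so they induce the same automorphism of $T$. At most one copy is left. If there is one, then $i$ is not in the hub, and the other copies can be conjugated to sites disjoint from it. In both cases $Q_0$ induces an abelian group on $T$.

As $G$ modulo its solvable radical acts faithfully on its socle, $Q_0$ is solvable. $\square$

### 7.2. Pairs of idempotents

Let $W$ be a finite-dimensional space with idempotents $e,f$, and let $W^{(\infty)}$ be the sum of one copy of $W$ for each site. Let $s_A(i,j)$, $s_{A'}(i,j)$, $s_B(i,j)$, $s_{B'}(i,j)$ exchange respectively the $e$-, $(1-e)$-, $f$- and $(1-f)$-parts of the coordinates $i$ and $j$. Call $W$ *admissible* if this defines an action of $\Gamma$.

**Lemma 7.2.** *For each finitary module $E$, the elements of $\Gamma$ that act trivially on $W^{(\infty)}$ for all simple admissible $W$ over the same field act trivially on the graded pieces of a finite filtration of $E$.*

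*Proof.* Let $E'$ be the submodule of vectors fixed by some $\Gamma_J$ with $J$ cofinite. By (7.1), $\Gamma$ is trivial on $E/E'$.

The permutations of the $X$-factors commute with those of the $X'$-factors. Conjugating (7.1) by the latter gives $(a-1)(a'-1)=0$ for any two such permutations $a,a'$. In particular $1-\sigma_{ij}=(1-s_X(i,j))+(1-s_{X'}(i,j))$.

Let $v\in E'$, let $i$ be a site, and let $j$ be large. The vector $(1-s_X(i,j))v$ is fixed by all permutations fixing $i$ and $j$. Let $v_i^X$ be its image under a permutation sending $(i,j)$ to $(1,2)$. It does not depend on $j$. Then $v_i:=v_i^X+v_i^{X'}$ does not depend on $X$. The vectors $v_i$ span a finite-dimensional space $W\subset E'$.

For distinct large $j,j'$ we have $(1-s_X(i,j'))(1-s_X(i,j))v=(1-s_X(i,j'))v$. Hence $(v_i^X)_1^X=v_i^X$, while $(v_i^{X'})_1^X=0$. So $v_i^X\in W$, and $w\mapsto w_1^X$ is an idempotent of $W$ sending $v_i$ to $v_i^X$. Call it $e$ for $X=A$ and $f$ for $X=B$.

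By the definitions, replacing $v$ with $s_X(i,l)v$ exchanges $v_i^X$ and $v_l^X$, and it leaves $v_i^{X'}$, $v_l^{X'}$ and the other coordinates unchanged. So the map $E'\to W^{(\infty)}$, $v\mapsto(v_i)$, respects the generators. Its kernel is fixed by $\Gamma$. Its image contains all vectors with coordinates $w,-w$ at two sites. Taking the second site large shows that the relations of $\Gamma$ hold on all of $W^{(\infty)}$. Thus $W$ is admissible, and we conclude with a composition series of $W$. $\square$

**Lemma 7.3.** *Every simple admissible $W$ has dimension $1$.*

*Proof.* A simple module for two idempotents has dimension $1$ or $2$. In dimension $2$ it is given by
$$e=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad f=\begin{pmatrix}1-t&1\\t(1-t)&t\end{pmatrix},\qquad t\ne0,1 .$$
Whenever $e\neq0$, let $w$ span $eW$, write $e=ww^*$ with $w^*$ a linear form, and note that $e(1-f)e=te$. In dimension $1$ this defines $t\in\{0,1\}$.

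Use sites named $0,0',1,1',\dots$ and set
$$h_j=s_{A'}(0,j')s_B(0,j),\qquad y_N=(h_N\cdots h_1)\,s_A(0,0')\,(h_N\cdots h_1)^{-1}.$$
By induction, $y_N=1-\alpha_N\alpha_N^*$ with
$$\alpha_N=t^Nw_0-w_{0'}+\sum_{j=1}^Nt^{j-1}\delta_j,\qquad\alpha_N^*=t^Nw^*_0-w^*_{0'}+\sum_{j=1}^Nt^{j-1}\delta^*_j .$$
Here subscripts indicate sites, $\delta_j=(fw)_j+((1-e)(1-f)w)_{j'}$, and $\delta_j^*=(w^*f)_j+(w^*(1-f)(1-e))_{j'}$. We have $\delta_j^*(\delta_j)=1-t^2$ and $\alpha_N^*(\alpha_N)=2$.

In dimension $2$ and for $N\geq1$, the element $y_0y_N$ has finite order. It acts on the plane $\langle\alpha_0,\alpha_N\rangle$ with determinant $1$ and trace $(1+t^N)^2-2$. So $t$ is algebraic over the prime field.

In characteristic $0$, the cases $N=1,2$ show that $t$ is an algebraic integer with all conjugates in $[-1,1]$. Hence $t=-1$. But then $y_0y_2$ is a nontrivial unipotent on its plane, which is impossible.

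The relations of $\Gamma$ define a quotient of $\mathbb Z[t,1/t(1-t)]$, and we have shown that all its residue fields are finite. It is therefore a finite ring. So there is one integer $N\ge1$ with $t^N=1$ in all admissible simple modules of dimension $2$.

Set $x=y_Ny_{2N}$, and take as hub the sites $j,j'$ with $N<j\le2N$. The element $x$ acts trivially when $\dim W=1$. When $\dim W=2$, write $\alpha=\alpha_N$ and $\alpha_{2N}=\alpha+d$, and similarly for the linear forms. Then $d$ and $d^*$ are nonzero and supported on the hub, while $\alpha$ and $\alpha^*$ are supported off it. Moreover $d^*(d)=t^{2N}(1-t^{2N})=0$. So $x$ is an Eichler transformation:
$$x=1+\alpha d^*-d\alpha^*-dd^*.\tag{7.3}$$
Two distinct copies of $x$ with the same hub satisfy $(x_1-1)(x_2-1)=0$, hence commute. By Lemma 7.2 and Proposition 7.1, $x$ is split.

Write $x_{ab}$ for the copy of $x$ on the $a$-th copy of the hub and the $b$-th copy of its remaining sites. As $x$ is split, $x_{11}x_{22}=x_{12}x_{21}$ in $\Gamma$. Formula (7.3) violates this relation. So dimension $2$ does not occur. $\square$

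## 8. Proofs of the main results

### 8.1. Proof of Theorem B

Let $\widetilde\Gamma$ be the free group on the symbols $s_X(i,j)$. It maps onto $\Gamma$. It also maps to $\mathrm S_\infty^4$, with coordinates indexed by $AB,AB',A'B,A'B'$: the symbol $s_X(i,j)$ goes to the transposition $(i\,j)$ in the two coordinates containing $X$. Denote this second map by $\rho$. Commutators of generators show that its image contains $\mathrm{Alt}_\infty^4$.

Let $Z\lhd\Gamma$ be the image of $\ker\rho$. By Lemmas 7.2 and 7.3, $Z$ acts unipotently on every finitary module. By Proposition 7.1, each element of $Z$ is completely split.

Write $X_i$ for the copy of $X$ at site $i$. Suppose that $g\in\Gamma$ has a lift whose image under $\rho$ fixes $i$ in the two coordinates containing $X$. *Then $g$ normalizes $X_i$.* Indeed, for a site $j$ not used by the lift,
$$g\,s_X(i,j)\,g^{-1}=s_X(i,j)\bigotimes_lu_l,\qquad u_l\in\mathrm O(V).$$
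Slicing along $j$ gives $gX_ig^{-1}=X_i\cdot\bigotimes_{l\ne j}u_l$. This set contains $1$, so it equals $X_i$. In particular, the factors $u_l$ of any element of $Z$ lie in the group $U$ of isometries of $V$ normalizing $A$ and $B$.

Let $P\subset\Gamma$ be the image of $\rho^{-1}(\mathrm{Alt}_\infty\times1\times1\times1)$. It normalizes $A'_i$ and $B'_i$, and it acts through a finite group on the ring they generate. Since $P/Z$ has no nontrivial finite quotient, each element of $P$ acts on this ring like an element of $Z$. The commutant of $A'$ and $B'$ is $A\cap B$. So each element of $P$ has the form $(\bigotimes u_i)h$, with $u_i\in U$ and $h$ in a tensor power of $A\cap B$. The same holds for the other three coordinates.

Let $R_1,\dots,R_4$ be the four intersections in the theorem. They commute with each other and are normalized by $U$. Let $R$ be the ring they generate. The cyclic permutation $\sigma$ of three whole sites has a lift whose image under $\rho$ lies in $\mathrm{Alt}_\infty^4$. Hence $\sigma=(\bigotimes u_i)h$ with $h$ in a tensor power of $R$. The slices of $\sigma$ at the first site span $\mathrm{End}(V)$ over $\mathbb Z$, and they lie in $u_1R$. Therefore $R=\mathrm{End}(V)$.

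Commuting subalgebras that generate a central simple algebra are central simple. So $R_1\otimes\dots\otimes R_4\to\mathrm{End}(V)$ is injective, and hence is an isomorphism. The $R_i$ are then Azumaya algebras over $\mathbb Z$. Thus $R_i=\mathrm{End}(N_i)$ for free $\mathbb Z$-modules $N_i$, and $V\simeq\bigotimes N_i$. Each $R_i$ is self-adjoint, so its involution is the adjoint for an inner product on $N_i$. The product of these inner products has the same adjoint as the inner product of $V$, hence is proportional to it. $\square$

### 8.2. Proofs of Corollary C and Theorem A

Factorizations into prime lattices exist by induction on the rank. Let $(A_i)$ and $(B_j)$ be the tensor factors of two of them. By Theorem B, each $A_i$ either equals $B_j$ or commutes with it. It cannot commute with every $B_j$, so the two sets of subrings coincide. This proves uniqueness. It also shows that $\mathrm O(V)$ permutes the $A_i$, which gives the rest of Corollary C.

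By Lemma 3.2 and Corollary C, the isometry classes of indecomposable lattices form a monoid $\mathcal M$ under $\otimes$. It is the product of the group $\mathbb R_{>0}$ of scalings with the free commutative monoid on the prime lattices. So it embeds in a totally ordered abelian group. The sign of the leading coefficient then makes $\mathbb Z[\mathcal M]$ a totally ordered domain.

By the Eichler–Kneser theorem, isometry classes of arbitrary lattices embed among the positive elements of $\mathbb Z[\mathcal M]$, with $\otimes$ going to the product. In a totally ordered domain, nonzero elements can be cancelled and $a\mapsto a^k$ is injective on positive elements. This proves Theorem A. $\square$
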